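# Quadratic Julia sets of positive area, without renormalization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the theorem of Buff and Chéritat that a quadratic Julia set can have positive area, both with a Cremer point and with a Siegel disk. The post-critical set is controlled by the Schwarz lemma in the parameter and a length–area estimate, in place of near-parabolic renormalization.

## Introduction

The Julia set of a quadratic polynomial $P$ is compact and nowhere dense, and in many situations its area is zero. This holds for instance:

- when $P$ is hyperbolic or has a parabolic cycle (Douady and Hubbard);
- when $P$ has no indifferent cycle and is not infinitely renormalizable (Lyubich [Ly], Shishikura);
- when $P$ has a Siegel disk whose rotation number is of bounded type [Pe], or is typical for Lebesgue measure [PZ].

Following a plan of Douady, Buff and Chéritat [BC2] found the first exceptions. We give a new proof of their two main theorems.

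**Theorem 1.** *Some quadratic polynomial with a Cremer fixed point has a Julia set of positive area.*

**Theorem 2.** *Some quadratic polynomial with a Siegel disk has a Julia set of positive area.*

They also sketch a construction of infinitely satellite renormalizable examples. That third result is not reproved here.

The hardest step in [BC2] is to keep the post-critical set of a perturbed polynomial close to the unperturbed Siegel disk. It is derived there, and in the variant [Ya], from the renormalization theory of Inou and Shishikura [IS]. Control of this kind is now also given by the a priori bounds of Dudko and Lyubich [DL2]. The later examples [AL], [DL1] rest on renormalization too. See [QQ] for recent arithmetic criteria.

Our proof uses no renormalization theory, and it does not use McMullen's density theorem. Apart from textbook material, it quotes three results, stated below as Theorems A, B and C:

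- bounded type Siegel disks are quasidisks, with Yoccoz's bound on the dilatation;
- Petersen's description of the corresponding Julia sets;
- the explosion of a parabolic point, which comes from the Yoccoz inequality.

The first two concern a single polynomial, and the dilatation bound tends to infinity along our perturbations. Two arguments are new. In §1.4 we read the width of the perturbed Siegel disk from the decay of its Green function. In §1.5 we enclose that disk by curves made of a stable piece of external ray and a short connecting arc, which is found by averaging.

**Credits.** The scheme of successive perturbations, the factorization in Lemma 2, the use of many scales in §1.7 and the argument of §2 come from [Ch] and [BC2]. The choice of $\alpha_n$ and the limit of the conformal radii are in [ABC]. Lemma 1 is classical averaging, and Lemma 8 is an argument of McMullen [Mc]. Cutting the plane by rays and chains of Fatou components goes back to [Pe], and is applied to perturbations in [DLS].

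## 1. The Cremer case

**Definition.** For $\theta\in\mathbb C$, let $P_\theta(z)=e^{2\pi i\theta}z+z^2$. Write $c_\theta$, $K_\theta$, $J_\theta$ and $G_\theta$ for its critical point, filled Julia set, Julia set and Green function. For real $\theta$, let $r(\theta)$ be the conformal radius of the Siegel disk $\Delta_\theta$ at $0$, with $r(\theta)=0$ if there is none. Let $\mathcal S$ be the set of irrationals of bounded type in $(1/3,2/3)$.

The *mirror image* of a set is its image under $z\mapsto 2c_\theta-z$, the map which exchanges the two preimages of a point.

### 1.1. Plan of the proof

**Proposition 1.** *Let $\alpha\in\mathcal S$ and $0<a<1$. There is a sequence $\alpha_n\to\alpha$ in $\mathcal S$ such that*
$$r(\alpha_n)\to a\,r(\alpha)\qquad\text{and}\qquad\liminf\operatorname{area}K_{\alpha_n}\ge\operatorname{area}K_\alpha .$$

The function $\theta\mapsto\operatorname{area}K_\theta$ is upper semicontinuous, because an escaping point still escapes for nearby parameters. So is $r$, because a limit of univalent linearizing maps is a linearizing map.

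*Proof of Theorem 1, assuming Proposition 1.* Start from any $\theta_0\in\mathcal S$. Choose inductively $\theta_k\in\mathcal S$ and nested closed intervals $I_k$, with $\theta_k$ interior to $I_k$, such that for $k\ge1$:

- $\operatorname{area}K_{\theta_k}\ge(1-2^{-k})\operatorname{area}K_{\theta_{k-1}}$;
- $r<2^{-k}$ on $I_k$;
- $I_k$ is shorter than $2^{-k}$ and misses the $k$-th term of an enumeration of $\mathbb Q$.

The limit $\theta$ is irrational and $r(\theta)=0$. So $0$ is a Cremer point and $J_\theta=K_\theta$. By semicontinuity, this set has area at least $\prod(1-2^{-k})\cdot\operatorname{area}K_{\theta_0}>0$. ∎

### 1.2. A more precise statement

We first recall what is known for bounded type rotation numbers.

**Theorem A** (Douady, Ghys, Herman, Świątek; Yoccoz). *There is an absolute constant $C$ with the following property. Suppose the partial quotients of $\theta\in\mathcal S$ are at most $A$, where $A\ge2$. Then $c_\theta\in\partial\Delta_\theta$, and the linearizing map $\psi_\theta:\mathbb D\to\Delta_\theta$ extends to a $C(\log A)^4$-quasiconformal homeomorphism of $\mathbb C$.*

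This is the surgery of [Do], performed with Yoccoz's extension $H$ of the conjugacy between the Blaschke circle map and the rotation. The dilatation of $H$ is $O(\log^2A)$ [PZ, Theorem C and §6]. The implied constant comes from the real bounds, which do not depend on the rotation number [Zh, §4]. The straightening map $\varphi$ has the same dilatation bound, and $\psi_\theta=\varphi\circ H^{-1}$, with $H$ extended by reflection. We normalize $\psi_\theta(1)=c_\theta$.

**Theorem B** (Petersen [Pe]; see also [YZ, §3]). *Let $\alpha$ be of bounded type.*

- *$J_\alpha$ is locally connected and has zero area.*
- *$K_\alpha$ is the union of $\overline\Delta_\alpha$ and disjoint continua $L_0,L_1,\dots$, called limbs. Each meets $\overline\Delta_\alpha$ in a single point, its root. The map $P_\alpha^j$ sends $L_j$ homeomorphically onto $L_0$, root to root. The root of $L_0$ is $c_\alpha$, and $L_0$ meets its mirror image only there.*
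- *There are Fatou components $B_0=\Delta_\alpha$ and $B_1,B_2,\ldots\subset L_0$, with $P_\alpha(B_{i+1})=B_i$ and $\overline B_i\cap\overline B_{i+1}\neq\emptyset$, which converge to the repelling fixed point $\beta$.*

From now on, fix $\alpha=[0;b_1,b_2,\dots]\in\mathcal S$ and $a\in(0,1)$. Let $p/q$ be the $n$-th convergent of $\alpha$, and put
$$\alpha_n=[0;b_1,\dots,b_n,\lceil a^{-q}\rceil,1,1,1,\dots],\qquad\tau=|q\alpha_n-p|.$$
Then $|\alpha-p/q|<q^{-2}$ and $\tau=a^qe^{o(q)}$. Moreover $d(j\alpha_n,\mathbb Z)\ge\tau$ for $0<j\le a^{-q}$.

We write $f,c,\Delta,\psi$ for the polynomial, critical point, Siegel disk and linearizing map at $\alpha$, and $g,c_n,\Delta_n,\psi_n$ for those at $\alpha_n$. We also set
$$\lambda=e^{2\pi i\alpha_n},\qquad\Delta(\rho)=\psi(D(0,\rho)),\qquad V(\delta)=\{z:d(z,\Delta)<\delta\}.$$
The mirror image of $\Delta_n$ is $\Delta_n'$. A *radius* of one of these disks is the image of a radius of $\mathbb D$.

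Throughout, $n$ is large and $o(\cdot)$ refers to $n\to\infty$. Constants $C$ depend only on $\alpha$ and $a$, unless they carry a subscript.

**Proposition 2.**

(a) *$(\Delta_n,0)$ converges to $(\Delta(a),0)$ in the sense of Carathéodory.*

(b) *For every $\delta>0$, the area of the set of points of $\Delta$ whose $g$-orbit leaves $V(\delta)$ tends to $0$.*

Say that sets $X_n$ have *density at least $\kappa$* in an open set $U_0$ if $\liminf\operatorname{area}(X_n\cap U)\ge\kappa\operatorname{area}U$ for every open $U\subset U_0$. In that case, for fixed $k$, the sets $g^{-k}(X_n)$ have density at least $\kappa$ in $f^{-k}(U_0)$. Indeed $g^k\to f^k$, and $f^k$ is almost affine on small disks away from its critical points.

Proposition 2 implies Proposition 1. Part (a) gives the limit of the radii. By (b), $K_{\alpha_n}$ has density $1$ in $\Delta$, hence in each $f^{-k}(\Delta)$, and these sets exhaust $K_\alpha$ up to measure zero.

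We will apply Theorem A to $\psi_n$ in the following form. A $Q$-quasiconformal map normalized like $\psi_n$ is Hölder on $\overline D(0,2)$, with exponent $1/Q$ and constant $e^{CQ^2}$, and so is its inverse. Here $Q\le Cq^4$. Put $\eta_m=\exp(-q^m)$. Then for each $m\ge8$ and $x,x'\in\overline D(0,2)$,
$$|x-x'|\le\eta_{m+5}\quad\Longrightarrow\quad|\psi_n^{\pm1}(x)-\psi_n^{\pm1}(x')|\le\eta_m.\tag{1}$$
We also fix a Hölder exponent $\gamma$ for $\psi$ and $\psi^{-1}$.

### 1.3. The control of the cycle

Put $h=\psi^{-1}\circ g\circ\psi$, $\omega=e^{2\pi ip/q}$ and $y=q^{-1/12}$. Let
$$\mathcal W_m=\{\theta:\ |\theta-\alpha|\le10q^{-2},\ \operatorname{Im}\theta\ge q^{-m}\}.$$

**Lemma 1.** *Fix $m\ge1$ and $r<1$.*

(a) *For $\theta\in\mathcal W_m$, we have $\Delta(1-y)\subset K_\theta$.*

(b) *Uniformly for $|w|\le r$ and $0\le j\le q^m$, we have $h^j(w)=\omega^jw\,(1+o(1/q))$.*

*Proof.* Let $|\theta-\alpha|\le10q^{-2}$ and write $\lambda_\theta=e^{2\pi i\theta}$. By Koebe's theorem, $\psi^{-1}\circ P_\theta\circ\psi$ is defined on $D(0,1-y/4)$. There it equals $\lambda_\theta w+R(w)$, with $R(w)=O(w^2)$ and $\|R\|\le Cq^{-2}y^{-2}$.

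Solve $\phi(\lambda_\alpha w)-\lambda_\alpha\phi(w)=R(w)$ by power series, and shrink the radius by $y/(4m+4)$. Since $|\lambda_\alpha^k-\lambda_\alpha|\ge1/(Ck)$ for $k\geq2$, Cauchy's estimates give $\|\phi\|+\|\phi'\|\le C_my^{-3}\|R\|$. After conjugation by $\mathrm{id}+\phi$, the new remainder is at most twice the modulus of
$$(\lambda_\theta-\lambda_\alpha)\phi(w)+\big[\phi(\lambda_\alpha w)-\phi(\lambda_\theta w)\big]+\big[R(w+\phi(w))-R(w)\big].$$
It is therefore at most $C_my^{-4}(q^{-2}+\|R\|)\|R\|\le\|R\|/q$.

After $m+1$ such steps, the map is within $q^{-m-2}$ of $w\mapsto\lambda_\theta w$ on $D(0,1-y/2)$. The total change of coordinate is $\mathrm{id}+o(1/q)$. If $\theta\in\mathcal W_m$, this disk is mapped into itself, which gives (a). For $\theta=\alpha_n$, adding the errors gives $h^j(w)=\omega^jw+o(1/q)$, and (b) follows from the Schwarz lemma. ∎

**Theorem C** ([Ch]; [BC1, Propositions 1 and 2]). *For $0<|\theta-p/q|<q^{-3}$, all fixed points of $P_\theta^q$ are simple. The $q+1$ of them which merge at $0$ as $\theta\to p/q$ are $0$ and a cycle of period $q$. This cycle is $\{\chi(s):s^q=\theta-p/q\}$, where $\chi$ is holomorphic on $D(0,q^{-3/q})$, $\chi(0)=0$ and $P_{p/q+s^q}(\chi(s))=\chi(\omega s)$.*

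**Lemma 2.** *The map $h$ has a cycle $w_1,\dots,w_q$ which converges to the circle $|w|=a$. Locally uniformly on $\{0<|w|<1,\ |w|\neq a\}$,*
$$|h^q(w)-w|=\max(a,|w|)^q\,e^{o(q)}.$$

*Proof.* The maps $\chi$ are uniformly bounded. Any limit $\chi_\infty:\mathbb D\to\mathbb C$ fixes $0$ and has a bounded $f$-invariant image, so it takes values in $\Delta$. By the Schwarz lemma, $|\psi^{-1}\chi_\infty(s)|\le|s|$. Thus $h$ has a cycle with $|w_j|\le a+o(1)$. By Lemma 1(b), along a subsequence this cycle equidistributes on a circle of some radius $b\le a$. Write
$$h^q(w)-w=w\,e_n(w)\prod_j(w-w_j).$$
Off that circle, $\frac1q\sum\log|w-w_j|\to\log\max(b,|w|)$.

The left side of the factorization is bounded. The maximum principle on disks of radius close to $1$ therefore gives $\limsup\frac1q\log|e_n|\le0$, locally uniformly in $\mathbb D$. Differentiating at $0$ gives $\frac1q\log|e_n(0)|\to\log(a/b)$, because $|\lambda^q-1|\asymp\tau$. Hence $b=a$, and this limit is $0$.

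Suppose $e_n$ has a zero in $D(0,r')$, and let $r'<r<1$. Since fixed points of $h^q$ are simple, this zero is neither $0$ nor a $w_j$. By Lemma 1(b), its orbit provides $q$ distinct zeros in $D(0,r'+o(1))$. Jensen's formula then gives $\frac1q\log|e_n(0)|\le\log(r'/r)+o(1)$, which is false for large $n$.

So $\frac1q\log|e_n|$ is eventually harmonic on each compact subset of $\mathbb D$. It tends to $0$ by Harnack's inequality. ∎

### 1.4. The perturbed Siegel disk

**Lemma 3.** *Fix $r<1$. For large $n$, the set $\Delta(r)$ does not meet $\Delta'_n$ and does not contain $\psi_n(e^{-\tau})$.*

*Proof.* Choose $r'$ with $\max(a,r)<r'<1$. By Lemma 2 and the maximum principle, $|g^q(z)-z|$ is exponentially small in $q$ on $\Delta(r')$.

Let $\ell$ be either a radius of $U=\Delta_n'$, or the arc $\psi_n([e^{-\tau},1))$ in $U=\Delta_n$. For $z\in\ell$ we have $d(z,\partial U)\le C|g^q(z)-z|$. In the first case this holds because $g^q(z)\notin U$. In the second, $g^q$ is a rotation by $\pm2\pi\tau$, so it moves $z$ by a definite hyperbolic distance.

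By (1), the end of $\ell$ corresponding to $|w|>1-\eta_{13}$ has diameter $o(1)$. The rest has hyperbolic length $O(q^{13})$, so its part inside $\Delta(r')$ has Euclidean length $o(1)$. Thus $\ell$ cannot cross the annulus $\Delta(r')\setminus\Delta(r)$. One endpoint of $\ell$, either $-\lambda$ or $c_n$, lies outside $\Delta(r')$. So $\ell$ misses $\Delta(r)$. ∎

**Proposition 3.** *Proposition 2(a) holds, and $\Delta_n$ has density at least $\kappa=a/40$ in $\Delta$.*

*Proof.* Let $u=-\log|\psi_n^{-1}|$ on $\Delta_n$, and $u=0$ elsewhere. This function is subharmonic off $0$. At $z=\psi_n(w)$ we have $|\nabla u|=1/|w\psi_n'(w)|$. Koebe's theorems give
$$d(z,\partial\Delta_n)\ge\frac{u}{2|\nabla u|},\qquad\text{and}\qquad|g^q(z)-z|\asymp\frac{\tau}{|\nabla u|}\quad\text{if }u(z)\ge\tau.\tag{2}$$
For the second estimate, note that $g^q$ then moves $z$ by a bounded hyperbolic distance.

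Let $M(\rho)$ be the maximum of $u\circ\psi$ on $|w|=\rho$, attained at a point $w_\rho$. It is convex in $\log\rho$. It is also the maximum of $u$ outside $\Delta(\rho)$. So $M$ is nonincreasing, and $M\ge\tau$ on compact subsets of $(0,1)$ by Lemma 3. Wherever $M$ is differentiable, $|M'(\rho)|=|\nabla(u\circ\psi)(w_\rho)|$.

Put $s(\rho)=d(\psi(w_\rho),\partial\Delta_n)/|\psi'(w_\rho)|$. By (2) and Lemma 2, almost everywhere and locally uniformly for $\rho\neq a$,
$$s(\rho)\ge\frac{M(\rho)}{2|M'(\rho)|},\qquad|M'(\rho)|=\min(1,a/\rho)^q\,e^{o(q)}.\tag{3}$$
Since $s$ is locally bounded, $M=O(|M'|)$. Also $M(\rho)\ge\int_\rho^{\rho+1/q}|M'|$. Therefore
$$M(\rho)=\min(1,a/\rho)^q\,e^{o(q)}\qquad(\rho\ne a).\tag{4}$$

Let $0<\rho_1<\rho_2<a$, and suppose $\partial\Delta_n$ meets $\Delta(\rho_1)$. This curve contains $c_n$, so it meets $\partial\Delta(\rho)$ for all $\rho\in[\rho_1,\rho_2]$. It is invariant, so $s(\rho)=O(1/q)$ on this interval by Lemma 1(b). By (3), $M(\rho_2)/M(\rho_1)$ is exponentially small, contrary to (4). Hence $\Delta_n$ eventually contains each compact subset of $\Delta(a)$. It omits the cycle of Lemma 2, and Proposition 2(a) follows.

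Now let $a<\rho_1<\rho_2<1$. By (4), for large $n$,
$$\int_{\rho_1}^{\rho_2}\frac{|M'|}{M}=q\log\frac{\rho_2}{\rho_1}+o(q)\le\frac qa\,(\rho_2-\rho_1).$$
So $s(\rho)\ge a/(4q)$ on at least half of $[\rho_1,\rho_2]$. For these $\rho$, Lemma 1(b) shows that $\psi^{-1}(\Delta_n)$ contains the $q$ equally spaced disks $D(\omega^jw_\rho,a/(6q))$. They cover a fraction at least $a/(6\pi)$ of the circle $|w|=\rho$.

In the limit, $\psi^{-1}(\Delta_n)$ therefore fills a fraction at least $a/(12\pi)$ of every polar rectangle in $a<|w|<1$. Together with Proposition 2(a), this gives the density bound. ∎

### 1.5. The control of the post-critical set

By Theorem A, the post-critical set of $g$ lies in $E=\overline\Delta_n$. This subsection proves the following.

**Proposition 4.** *For every $\delta>0$, we have $E\subset V(\delta)$ for large $n$.*

#### 1.5.1. The critical point escapes slowly

**Lemma 4.**

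(a) *There is $\sigma>0$ such that $G_\theta(c_\theta)\le\exp(-|\theta-\alpha|^{-\sigma})$ for all complex $\theta$ near $\alpha$.*

(b) *If $\theta=p/q+t$ and $|t|\le q^{-6}$, then $G_\theta(c_\theta)\le C\exp\big(-1/(Cq^4|t|)\big)$.*

*Proof.* (a) We first show that $|(f^k)'|\le k^C$ on $\partial\Delta$ for $k\ge2$. Let $|w|=1$, and define $s$ by $s^\gamma=k^{-1-1/\gamma}$. Let $z_i$ and $\tilde z_i$ be the $f$-orbits of $\psi(w)$ and $\psi((1-s)w)$. Then $|z_i-\tilde z_i|\le Cs^\gamma$, and $|(f^k)'(\tilde z_0)|\le Cs^{-4}$ by Koebe's theorem. Since $f'(z)=2(z-c)$,
$$|(f^k)'(z_0)|\le Cs^{-4}\prod_{i<k}\Big(1+\frac{Cs^\gamma}{|\tilde z_i-c|}\Big).$$
As $\alpha$ has bounded type, $|\tilde z_i-c|\ge k^{-1/\gamma}/C$ for all $i<k$ but at most one. For that one, $|\tilde z_i-c|\ge s^{1/\gamma}/C$. The bound follows.

Put $\varepsilon=|\theta-\alpha|$ and $d_j=P_\theta^j(c_\theta)-f^j(c)$. As long as $|d_j|\le1$,
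$$d_{j+1}=f'(f^j(c))\,d_j+d_j^2+O(\varepsilon).$$
Hence $|d_j|\le k^C(\varepsilon+\max_{i<j}|d_i|^2)$ for $j\le k$. If $4k^{2C}\varepsilon\le1$, induction gives $|d_j|\le2k^C\varepsilon\le1$ for all $j\le k$. Then $G_\theta(c_\theta)=O(2^{-k})$, which proves (a).

(b) Let $\mu(t)$ be the multiplier of the cycle in Theorem C. On $|t|<q^{-3}$ it is holomorphic, is bounded by $C^q$, and equals $1$ only at $t=0$. The indices of the $q+1$ merging fixed points have sum
$$\frac1{1-e^{2\pi iqt}}+\frac q{1-\mu(t)},$$
which stays bounded as $t\to0$. So $\mu'(0)=-2\pi iq^2$.

The function $\log\frac{\mu(t)-1}{\mu'(0)t}$ is thus holomorphic, vanishes at $0$, and has real part at most $Cq$. By the Borel–Carathéodory inequality, it is $O(q^4|t|)$ for $|t|\le q^{-5}$. For these $t$,
$$|\mu(t)|^2=1+4\pi q^2\operatorname{Im}t+O(q^6|t|^2).$$

Put $Z=1/t$, with $|Z|\ge q^5$. The cycle is attracting when $\operatorname{Im}Z>Cq^4$, and $0$ is attracting when $\operatorname{Im}Z<0$. So the bounded subharmonic function $Z\mapsto G_\theta(c_\theta)$ vanishes outside a horizontal strip of width $Cq^4$. The Phragmén–Lindelöf principle in the two half-strips $|\operatorname{Re}Z|\ge q^5$ gives (b). ∎

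#### 1.5.2. External rays are stable

Let $F_0$ be the union of the sets $\overline B_i$ of Theorem B, the point $\beta$, and the external ray of $f$ of angle $0$, which lands at $\beta$. Put $F_l=f^{-l}(F_0)$. The sets $F_0$ and $F_0\cap K_\alpha$ are path connected and contain the critical value. So $F_l$ and $F_l\cap K_\alpha$ are path connected.

Let $O_m$ be the set of $z$ such that $G_\theta(z)\notin(0,1/q)$ for every $\theta\in\mathcal W_m$.

**Lemma 5.**

(a) *For every $\delta>0$ there is $l$ such that each path in $\{G_\alpha<2^{-l}\}\setminus F_l$ has diameter at most $\delta$.*

(b) *There is $\nu>0$ such that, for all fixed $l$ and $m$ and for large $n$, each point of $F_l$ is within $q^{-\nu}$ of $O_m$.*

*Proof.* (a) The $2^l$ rays in $F_l$ cut $\{0<G_\alpha<2^{-l}\}$ into $2^l$ cells. They land on the path connected set $F_l\cap K_\alpha$, so a component of $\mathbb C\setminus F_l$ meets at most one cell. Its points on $J_\alpha$ lie in the closure of that cell.

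By local connectivity, for large $l$ the cells have diameter less than $\delta/3$, and so do all bounded Fatou components not contained in $F_l$. A path as in (a) lies either in one such component, or in the union of one closed cell and such components touching it.

(b) Let $k=\lfloor\frac1{10}\log q\rfloor$. For $\theta\in\mathcal W_m$, the orbits of a point under $f$ and $P_\theta$ stay within $1/q$ of each other for $2k$ steps, or until the $f$-orbit first leaves $D(0,4)$. Put
$$T=\Delta(1-2y)\cup\{|z|\ge4\}.$$
If $f^i(z)\in T$ for some $i\le2k$, then either $G_\theta(z)=0$ by Lemma 1(a), or $G_\theta(z)\ge2^{-2k}/C\ge1/q$. So $z\in O_m$.

Let $T_k=\bigcup_{i\le k}f^{-i}(T)$. Each point of $\overline B_0$ is joined to $\Delta(1-2y)$ by a radial arc of diameter $O(y^\gamma)$. The mirror images of these arcs join the points of $\overline B_1$ to $T_1$. For $i\ge1$, the inverse branches $\overline B_i\to\overline B_{i+1}$ are locally Lipschitz, and for large $i$ they are contractions. Hence $\overline B_0,\dots,\overline B_k$ lie within $O(y^\gamma)$ of $T_k$.

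The part of the ray where $G_\alpha\ge C2^{-k}$ lies in $T_k$. Since $\beta$ is repelling, the rest of $F_0$ is within $Ce^{-k/C}$ of $B_k$. So $F_0$ is within $q^{-3\nu}$ of $T_k$, for some $\nu>0$.

Finally, $c$ is not periodic, so all critical points of $f^l$ are simple. Therefore $F_l$ is within $C_l\,q^{-3\nu/2}\le q^{-\nu}$ of $f^{-l}(T_k)\subset O_m$. ∎

Let $\Psi_\theta$ be the inverse Böttcher map. It is holomorphic in $(\theta,\zeta)$ where $\log|\zeta|>G_\theta(c_\theta)$, and $\Psi_\theta(\zeta)-\zeta$ is uniformly bounded for $\theta$ near $\alpha$.

**Proposition 5.** *For each $m$, we have $\Psi_{\alpha_n}-\Psi_\alpha\to0$ uniformly on $\{\log|\zeta|\ge\eta_m\}$.*

*Proof.* Fix such a $\zeta$ and put $\xi(\theta)=\Psi_\theta(\zeta)$. If $\log|\zeta|\ge1/q$, then $\xi$ is holomorphic on $D(\alpha,1/q)$ by Lemma 4(a). The Schwarz lemma then gives $\xi(\alpha_n)-\xi(\alpha)=O(1/q)$. So assume $\log|\zeta|<1/q$.

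The function $\xi$ is holomorphic on the upper half-plane. By Lemma 4, it is also holomorphic on the disks of radius $q^{-m'}$ about $\alpha$ and $p/q$, for some $m'\ge6$ depending on $m$. Put $s=q^{-m'-1}$. By the Schwarz lemma,
$$\xi(\alpha)-\xi(\alpha+is)=O(1/q),\qquad\xi(\alpha_n)-\xi(p/q+is)=O(1/q).$$
Let $\ell$ be the hyperbolic geodesic from $\alpha+is$ to $p/q+is$. It remains to show that $\operatorname{diam}\xi(\ell)\to0$.

The length of $\ell$ is at most $C_m\log q$. Its hyperbolic $1$-neighborhood lies in $\mathcal W_{m'+2}$. There $\xi$ omits the set $O=O_{m'+2}$, because $G_\theta(\xi(\theta))=\log|\zeta|\in(0,1/q)$.

Given $\delta$, take $l$ from Lemma 5(a). For large $n$ we have $G_\alpha<2^{-l}$ on $\xi(\ell)$. Suppose $\xi(\theta_1)\in F_l$ for some $\theta_1\in\ell$. For $\theta\in\ell$, put
$$\varrho=\varrho(\theta)=q^{-\nu}+|\xi(\theta)-\xi(\theta_1)|.$$
Being connected and unbounded, $F_l$ has a point at distance $3\varrho$ from $\xi(\theta_1)$. By Lemma 5(b), there are $o,o'\in O$ with $|o-\xi(\theta)|\le\varrho$ and $\varrho\le|o-o'|\le5\varrho$.

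Apply Schottky's theorem to $(\xi-o)/(o'-o)$ on the unit hyperbolic ball about $\theta$. It shows that the derivative of $\xi$ at $\theta$, per unit of hyperbolic length, is at most $C_0\varrho$, where $C_0$ is absolute. Hence
$$\varrho(\theta)\le q^{-\nu}\exp\big(C_0\,d_{\rm hyp}(\theta,\theta_1)\big).$$

Cut $\ell$ into $k$ arcs of length at most $\frac{\nu}{2C_0}\log q$, where $k$ is independent of $n$ and $l$. If the image of an arc meets $F_l$, its diameter is at most $2q^{-\nu/2}$. Otherwise its diameter is at most $\delta$. So $\operatorname{diam}\xi(\ell)\le k\delta$ for large $n$, and $\delta$ was arbitrary. ∎

#### 1.5.3. Short connections

Let $E'$ be the mirror image of $E$. Since $g$ is injective on $E$, we have $E\cap E'=\{c_n\}$.

We use the following length–area inequality. Let $\varphi$ be univalent on $\mathbb D$. Let $I$ be a radial segment of hyperbolic length at most $L$, where $L\geq1$, and let $I^*$ be its hyperbolic $1$-neighborhood. Then
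$$\operatorname{length}(\varphi(I))^2\le CL\operatorname{area}\varphi(I^*).\tag{5}$$
To see this, cut $I$ into pieces of length at most $1$, apply Koebe's theorem to each, and use the Cauchy–Schwarz inequality.

Put $N=q^{26}$.

**Lemma 6.** *For $1\le j\le N$ there is a path $\pi_j$, disjoint from $E'$, from $\psi_n(\lambda^{-j})$ to a point where $G_{\alpha_n}\ge\eta_{27}$. These paths satisfy $\frac1N\sum_j(\operatorname{diam}\pi_j)^2\to0$.*

*Proof.* Let $\beta_n=1-\lambda$ be the repelling fixed point of $g$, and let $s=d(\beta_n,E)$. We need three facts about the disk $D(\beta_n,s)$.

First, $s\ge\eta_{19}$. Otherwise, take points of $E$ at distances $s$ and $2s$ from $\beta_n$. Linearizing at $\beta_n$ shows that some iterate of $g$ moves them a definite distance apart. But $g$ acts on $E$ as a rotation, so two applications of (1) keep their orbits within $\eta_8$ of each other.

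Second, $E'$ has a point $z'$ in $D(\beta_n,0.8s)$. Take $z\in E$ nearest to $\beta_n$, and let $z'$ be a preimage of $z$ with $|z'-\beta_n|\le|z'+1|$. Since $\alpha_n\in(1/3,2/3)$, we have $|z'+1|\ge|2-\lambda|/2\ge\sqrt7/2$. The identity $z-\beta_n=(z'-\beta_n)(z'+1)$ gives $|z'-\beta_n|<0.8s$. Hence $z'\notin E$, and so $z'\in E'$.

Third, $D(\beta_n,s/2)$ contains a disk $D$ of radius $s/C$ on which $G_{\alpha_n}$ takes values in an interval $(t,2t)$, with $t\ge s^C/C$. To find it, pull back a fixed small escaping disk near $\beta$ by the branch of $g^{-1}$ which fixes $\beta_n$. The sets $g^{-j}(D)$ are pairwise disjoint.

Let $\pi$ be the path which follows a radius of $\Delta'_n$ from $c_n$ to the center, then a radius to $z'$, then the straight segment to the center of $D$. It meets $E$ only at its starting point. Let $\pi_j$ be its lift under $g^j$ starting at $\psi_n(\lambda^{-j})$. This lift misses $E'$, because $g^j(E')\subset E$ and its starting point lies in $E\setminus\{c_n\}$. At its other end, $G_{\alpha_n}\ge2^{-N}t\ge\eta_{27}$.

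By (1), the ends of radii corresponding to $|w|>1-\eta_{25}$ have diameter at most $\eta_{20}$. So $\pi$ splits into three consecutive parts.

- The first lies in $\overline D(c_n,\eta_{20})$. For $1\le i\le N$ we have $|\lambda^i-1|\ge\tau>\eta_8$. So by (1), $g^j$ has no critical value in $D(c_n,\eta_{13})$. By the Schwarz lemma, the lifts of this part have diameter $O(\eta_{20}/\eta_{13})$.
- The second consists of two radial arcs of $\Delta_n'$, of hyperbolic length $O(q^{25})$. Its lifts lie in distinct Fatou components. By (5), the squares of their diameters have sum $O(q^{25})$.
- The third lies in $D(\beta_n,0.9s)$. The branches of $g^{-j}$ are univalent on $D(\beta_n,s)$. By Koebe's theorem, the squared diameter of the $j$-th lift is at most $C\operatorname{area}g^{-j}(D)$. These numbers have a bounded sum.

The three contributions to the mean all tend to $0$. ∎

**Lemma 7.** *Let $x\in\partial\Delta$. There are paths $\Gamma_n$ from $0$ to $\infty$, disjoint from $E'$, with the following property. Every subsequence has a further subsequence converging uniformly on the sphere to the radius of $\Delta$ ending at $x$, followed by an external ray of $f$ landing at $x$.*

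*Proof.* Fix $r\in(a,1)$. The $N$-th iterate of $\psi_n(\lambda^{-N})$ is $c_n$, so by Lemma 1(b) this point is outside $\overline{\Delta(r)}$. Choose $t>0$ with $\psi_n(e^{-t}\lambda^{-N})\in\partial\Delta(r)$. Then $t\le M(r)$. By Lemma 1(b), the points
$$z_j=\psi_n(e^{-t}\lambda^{-j}),\qquad1\le j\le N,$$
equidistribute on $\partial\Delta(r)$ in the coordinate $\psi^{-1}$.

Let $\ell_j$ be the radial arc of $E$ from $z_j$ to $\psi_n(\lambda^{-j})$. We split it according to the value of the function $u$ of §1.4.

- Where $u\ge\tau$, its hyperbolic length is at most $\log(M(r)/\tau)=q(\log(1/r)+o(1))$, by (4). Since $M(r)$ and $N\tau$ are exponentially small, the $1$-neighborhoods of two such pieces are disjoint unless their indices agree modulo $q$. By (5), the mean of the squared lengths is at most $C\log(1/r)+o(1)$.
- Where $\eta_{13}\le u\le\tau$, its hyperbolic length is $O(q^{13})$. The angles $j\alpha_n$ are $\tau$-separated, so the $1$-neighborhoods have bounded overlap. By (5), the mean of the squared lengths is $O(q^{13}/N)$.
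- Where $u\le\eta_{13}$, its diameter is at most $\eta_8$.

Together with Lemma 6, this gives
$$\limsup_{n\to\infty}\frac1N\sum_j\operatorname{diam}(\ell_j\cup\pi_j)^2\le C\log(1/r),$$
where $C$ does not depend on $r$.

Let $\delta>0$. The limiting proportion of the $z_j$ in $D(x,\delta)$ stays bounded below as $r\to1$. So for $r$ close to $1$ and large $n$, some $\ell_j\cup\pi_j$ lies in $D(x,2\delta)$.

Let $\Gamma_n$ follow the radius of $\Delta$ from $0$ to this $z_j$, then $\ell_j$, then $\pi_j$, then the external ray of $g$ out to $\infty$. The first piece misses $E'$ by Lemma 3. The second lies in $E\setminus\{c_n\}$, the third is covered by Lemma 6, and the last lies outside $K_{\alpha_n}$. So $\Gamma_n$ misses $E'$.

Now let $\delta$ tend to $0$ slowly with $n$. The ray piece starts at a point $\Psi_{\alpha_n}(\zeta_n)\to x$, with $\log|\zeta_n|\ge\eta_{27}$. Pass to a subsequence on which $\zeta_n$ converges. By Proposition 5 and the continuity of $\Psi_\alpha$ up to the unit circle, the ray pieces converge to a ray of $f$ landing at $x$. ∎

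#### 1.5.4. Proof of Proposition 4

Let $X$ be a Hausdorff limit of the sets $E$, and let $X'$ be its mirror image, the corresponding limit of the $E'$. Both lie in $K_\alpha$, and $f(X)\subset X$. We must show that $X\subset\overline\Delta$.

We claim that $X'\subset L_0$. Suppose $z\in X'\setminus L_0$. By Lemma 3, $z\notin\Delta$. Let $z^*$ be $z$ itself if $z\in\partial\Delta$, and the root of the limb containing $z$ otherwise. Then $z^*\neq c$. Choose $x_1,x_2\in\partial\Delta$ separating $z^*$ from $c$ in $\partial\Delta$.

The two limit paths of Lemma 7 for $x_1$ and $x_2$ form a Jordan curve on the sphere. It meets $K_\alpha$ only in two closed radii of $\Delta$, so it separates $z$ from $c$. The approximating closed curves then separate fixed small neighborhoods of $z$ and $c$. But they miss $E'$, which is connected and meets both neighborhoods. This proves the claim.

Taking mirror images gives $X\cap L_0\subset\{c\}$. By Theorem B, every point of $K_\alpha\setminus\overline\Delta$ has an iterate in $L_0\setminus\{c\}$. Since $f(X)\subset X$, we conclude that $X\subset\overline\Delta$. ∎

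### 1.6. Fatou components near the boundary of the Siegel disk

**Lemma 8.** *There is $C$ with the following property. Let $\delta>0$, and suppose $d=d(z,\Delta)>0$ is small enough in terms of $\delta$. Then there is a closed disk $B$ of radius $d/C$ such that:*

- *a path of length at most $Cd$ joins $z$ to $B$, and both the path and $B$ stay at distance at least $d/C$ from $\Delta$;*
- *all images $f^j(B)$ lie in $V(\delta)$, and one of them lies in $\Delta$.*

*Proof.* Measure angles on $\partial\Delta$ by means of the quasisymmetric map $\psi$. Let $D(x,t)$, in this proof only, denote the diameter of the arc of angular radius $t$ about $x\in\partial\Delta$. Take $x$ nearest to $z$, and take $t$ with $D(x,t)=d$. Let $x_j$ be the point of $\partial\Delta$ with $f^j(x_j)=c$.

Since $\alpha$ has bounded type, some $x_k$ with $k\le C/t$ is within angle $t$ of $x$. For the same reason, $f(c),\dots,f^k(c)$ are at angle at least $t/C$ from $c$. They therefore avoid a disk about $c$ of radius $2s$, where $s\asymp D(c,t)$. For $j\le k$, the branch $\varphi_j$ of $f^{-j}$ sending $c$ to $x_j$ is univalent on this disk.

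The concentric disk $U$ of radius $s$ contains an arc of $\partial\Delta$ about $c$ of angular radius $\asymp t$. On this arc $\varphi_j$ acts as a rotation. By Koebe's theorem, $\operatorname{diam}\varphi_j(U)\asymp D(x_j,t)$. This is uniformly small when $d$ is small, and it is comparable to $d$ when $j=k$.

The mirror image $B_1$ of $\Delta$ is a quasidisk, so $B_1\cap U$ contains a disk of radius $\asymp s$. The image of that disk under $\varphi_k$ misses $\Delta$, is mapped into $\Delta$ by $f^{k+1}$, and contains a disk of radius $\asymp d$. Take for $B$ a smaller concentric disk. The path exists because the exterior of a quasidisk is a uniform domain. ∎

### 1.7. End of the proof

It remains to prove Proposition 2(b). Put $H(z)=\sup_{j\ge0}d(g^j(z),\Delta)$.

**Lemma 9.** *There is $C$ with the following property. For every $\delta>0$, every small enough $s>0$, and all large $n$,*
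$$\operatorname{area}\{z\in\Delta:H(z)>s\}\le C\operatorname{area}\{z\in\mathbb C:s/C\le H(z)<\delta\}.$$

*Proof.* Apply Lemma 8 at the points of a finite $s/10$-net in $W=\{s\le d(\cdot,\Delta)\le7s\}$. Each point of $W$ is then joined to one of finitely many disks $B$ by a path as in that lemma. For large $n$, Propositions 3 and 4 give the following.

- Each such path, together with its disk, is covered by a chain of boundedly many disks of radius $s/C$ whose doubles miss $E$.
- Every point of $\Delta$ is within $s$ of $E$, and $E\subset V(s/2)$.
- Each $B$ has a subset $B^*$, of relative area at least $\kappa/2$, on which $H<\delta$. Namely, if $f^i(B)\subset\Delta$, take $B^*=B\cap g^{-i}(\Delta_n)$.

Let $z\in\Delta$ with $H(z)>s$, and write $z_j=g^j(z)$. Let $k$ be the first time at which $d(z_k,\Delta)\ge s$. Then $z_k\in W$, since $|f'|\le6$ near $\overline\Delta$.

For $j\le k$, let $\varphi_j$ be the branch of $g^{-(k-j)}$ sending $z_k$ to $z_j$. Since $E$ contains the post-critical set, $\varphi_j$ continues along the chain from $z_k$ to $B$, with bounded distortion.

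The set $\varphi_j(D(z_k,s/2))$ misses the invariant set $E$, while $d(z_j,E)\le8s$. So $|\varphi_j'(z_k)|\le C$ by Koebe's one-quarter theorem, and $\varphi_j(B)\subset V(Cs)$. For small $s$, it follows that $s/C\le H<\delta$ on $\varphi_0(B^*)$.

By bounded distortion, $\varphi_0(B^*)$ fills a definite fraction of a disk centered at $z$. The Vitali covering lemma, applied to these disks, gives the inequality. ∎

*Proof of Proposition 2(b).* Fix $\delta>0$ and an integer $k$. Put $\delta_1=\delta$. For $i=1,\dots,k$, choose $s_i<\delta_i$ so that Lemma 9 applies to $\delta_i$ and $s_i$, and put $\delta_{i+1}=s_i/C$.

The $k$ sets $\{\delta_{i+1}\le H<\delta_i\}$ are disjoint and lie in $V(\delta)$. Adding the $k$ inequalities gives
$$\limsup_{n\to\infty}\operatorname{area}\{z\in\Delta:H(z)\ge\delta\}\le\frac Ck\operatorname{area}V(\delta).$$
Let $k\to\infty$. This proves Proposition 2, and with it Theorem 1. ∎

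## 2. The linearizable case

Fix $\theta_0\in\mathcal S$ and $0<\rho<r(\theta_0)$. We now let the conformal radii decrease to $\rho$, and keep track only of the orbits which avoid the part of the Siegel disk that survives.

**Definition.** If $r(\theta)>\rho$, let $U_\theta$ be the invariant open subdisk of $\Delta_\theta$ of conformal radius $\rho$. Let $Y_\theta$ be the set of points of $K_\theta$ whose orbit never enters $U_\theta$.

**Proposition 6.** *In the setting of §1.2, suppose that $a\,r(\alpha)>\rho$. Then $\liminf\operatorname{area}Y_{\alpha_n}\ge\operatorname{area}Y_\alpha$.*

*Proof.* By Proposition 2(a), $\overline U_{\alpha_n}\to\overline U_\alpha$ in the Hausdorff topology. The mirror image of $\overline U_\alpha$ is disjoint from $\overline\Delta$. So for small $\delta$ and large $n$, the mirror image of $U_{\alpha_n}$ misses $V(\delta)$.

A $g$-orbit can enter $U_{\alpha_n}$ only from this mirror image. By Proposition 2(b), $Y_{\alpha_n}$ therefore has density $1$ in the annulus $\Delta\setminus\overline U_\alpha$. Since $g^{-1}(Y_{\alpha_n})\subset Y_{\alpha_n}$, it also has density $1$ in all iterated $f$-preimages of this annulus. These cover $Y_\alpha$ up to measure zero. ∎

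*Proof of Theorem 2.* The set $Y_{\theta_0}$ contains an annulus, so its area is positive. Choose $\theta_k$ and $I_k$ as in §1.1, replacing the first two conditions by:

- $\operatorname{area}Y_{\theta_k}\ge(1-2^{-k})\operatorname{area}Y_{\theta_{k-1}}$;
- $r(\theta_k)>\rho$, and $r<\rho+2^{-k}$ on $I_k$.

This is possible by Propositions 2(a) and 6. The limit $\theta$ satisfies $r(\theta)\le\rho$ by construction, and $r(\theta)\ge\rho$ by semicontinuity. So $P_\theta$ has a Siegel disk of conformal radius $\rho$. The linearizing maps, normalized to have derivative $1$ at $0$, converge on $D(0,\rho)$. Hence each compact subset of $\Delta_\theta$ lies in $U_{\theta_k}$ for large $k$.

Let $z$ belong to infinitely many $Y_{\theta_k}$. Its $P_\theta$-orbit can neither escape nor enter $\Delta_\theta$, since either event would exclude $z$ from $Y_{\theta_k}$ for all large $k$. Thus $z\in J_\theta$. By Fatou's lemma,
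$$\operatorname{area}J_\theta\ge\limsup_{k\to\infty}\operatorname{area}Y_{\theta_k}\ge\prod_{k\ge1}(1-2^{-k})\cdot\operatorname{area}Y_{\theta_0}>0.\qquad∎$$
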